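\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\title[Links of isolated SL singularities]{The links of isolated special Lagrangian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which manifolds occur as the link of an isolated special Lagrangian (SL) singularity in $\C^m$, $m\geq4$. A closed $(m-1)$-manifold occurs if and only if it is orientable and its complexified tangent bundle is trivial. In particular all closed orientable $3$-manifolds occur in $\C^4$, and for $m\geq5$ every finitely presented group is the fundamental group of a link.

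The singularities are embedded and area-minimizing for the flat metric. Their tangent cones are unions of planes, and their topology is carried by an SL conifold in $\C^{m-1}$ which shrinks along a ray.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A submanifold of a Calabi--Yau manifold is \textit{special Lagrangian} (SL) if it is calibrated by the real part of the holomorphic volume form \cite{HL}. Smooth compact SLs move in smooth moduli spaces \cite{McL}, but they can degenerate, and a compactification of these spaces has to include singular objects. It is therefore a basic problem to find out what an SL singularity can look like.

The first invariant of an isolated singularity is its \textit{link}, the intersection with a small sphere centred at the singular point. In algebraic geometry the question of which links occur has a long history. Mumford \cite{Mum} showed that a normal surface singularity cannot have a simply connected link, Brieskorn \cite{Br} found exotic spheres among links of hypersurface singularities, and Kapovich and Koll\'ar \cite{KK} realized all finitely presented fundamental groups. For real algebraic sets there is a complete answer, due to Akbulut and King \cite{AK}.

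In SL geometry attention has centred on singularities modelled on cones with smooth link. Their deformations and desingularizations were studied by Joyce \cite{JV} and, within the category of \textit{conifolds} in $\C^m$, by Pacini \cite{P1}, \cite{P2}. Examples come from symmetry \cite{HL}, \cite{Has}, \cite{Jsym}, from integrable systems \cite{CM}, \cite{HOP} and from gluing \cite{HK}. Each of these methods produces links of special topological types.

There is one evident restriction on the link $\Sigma$. An SL submanifold is oriented, and its complexified tangent bundle is the restriction of $T\C^m$. Hence $\Sigma$ is orientable and $T\Sigma\otimes\C$ is trivial. This condition uses almost nothing of the SL equation, which is elliptic and is usually far more restrictive than its Lagrangian counterpart; see Haskins and Pacini \cite{HP} for a comparison. Our main result, Theorem \ref{thm:main}, says that there is nevertheless no other restriction.

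\begin{quote}
\textit{Let $m\geq4$. A closed $(m-1)$-manifold $\Sigma$ is the link of an isolated singularity of an embedded SL submanifold of a ball in $\C^m$ if and only if $\Sigma$ is orientable and $T\Sigma\otimes\C$ is trivial.}
\end{quote}

The link is prescribed up to diffeomorphism, without stabilization, and the ambient metric is not perturbed. To obtain this we do not ask the tangent cone to have a smooth link. For connected $\Sigma$ it will be a union of planes through a common line, and the topology of $\Sigma$ is visible only at a smaller scale. At distance $t$ along one half of the line we insert a copy, of size comparable to $t^2$, of an SL conifold $N\subset\C^{m-1}$ diffeomorphic to $\Sigma$ minus finitely many points. The ends of $N$ are planar and the planes of the tangent cone cap them off by discs. This restores $\Sigma$, however many ends $N$ has. The idea of placing shrinking smoothings along the axis of a cylindrical cone comes from Sz\'ekelyhidi \cite{Sz} and, in the SL setting, from Ye \cite{Ye}.

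The paper is organized as follows. Section \ref{s:tools} collects the perturbation theory used throughout. Section \ref{s:models} constructs $N$, starting from the Gromov--Lees theorem, and arranges that its Legendrian lift is embedded. Section \ref{s:susp} builds the singularity from $N$. The main analytic difficulty there is embeddedness, because sheets of the approximate solution pass closer to each other than the size of the correction. Section \ref{s:links} proves the classification and compares it with earlier work.

\medskip
\textbf{Important remark:} Throughout, $m\geq4$ and $n:=m-1\geq3$. The Laplacian is $\Delta=\operatorname{div}\nabla$, and $\Delta_0$ is the Euclidean one. We fix a smooth function $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\section{Geometry and analysis of Lagrangian immersions}\label{s:tools}

\subsection{Normal graphs}
In this subsection the dimension is arbitrary. On complex Euclidean space set $\omega(a,b)=\langle ia,b\rangle$ and $\lambda_z(a)=\frac12\omega(z,a)$, so that $d\lambda=\omega$. Let $\Omega$ be the standard holomorphic volume form.

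A Lagrangian immersion $\iota$ of an oriented manifold $L$ satisfies $\iota^*\Omega=e^{i\theta}\operatorname{vol}$. It is \textit{graded} if the \textit{phase} $\theta$ is given as a real-valued function, and it is SL if $\theta=0$. Its mean curvature vector is $\vec H=i\iota_*\nabla\theta$. It is \textit{exact} if $\iota^*\lambda=d\beta$ for some function $\beta$, and we then call $(\iota,\beta)$ its \textit{lift}. We write $h(X,Y,Z)=\langle \mathrm{II}(X,Y),i\iota_*Z\rangle$, and $h_v$ for the endomorphism $h(v,\cdot,\cdot)$.

\begin{definition}
A positive function $\varrho$ on $L$ is a \textit{scale function} if there are constants $C_j$ with the following properties. The intrinsic ball of radius $\varrho(x)/C_0$ about any $x$ is relatively compact, $C_0^{-1}\leq\varrho/\varrho(x)\leq C_0$ on this ball, and $\varrho^{j+1}|\nabla^jh|\leq C_j$ for all $j\geq 0$.
\end{definition}

For some $c>0$ the ball $B_x$ of radius $c\varrho(x)$ is then a graph of small slope over the tangent plane. For a tensor $T$ and a function $u$ we define the scale-invariant local norms
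\[
[T]_k(x):=\sum_{j\leq k}\varrho(x)^j\sup_{B_x}|\nabla^jT|+\varrho(x)^{k+1/2}\operatorname{H\ddot ol}_{1/2}(\nabla^kT;B_x),
\qquad \nn{u}:=\varrho^{-1}[du]_1 .
\]
Schauder estimates hold uniformly in these norms. If two metrics differ by at most a small number $\epsilon$ in $[\cdot]_2$, their Laplacians satisfy $[(\Delta-\Delta')u]_0\leq C\epsilon\nn u$.

\begin{lemma}\label{l:graph}
Suppose $\nn u$ is small. Let $v$ be the small vector field solving $v^\flat-\frac12h(v,v,\cdot)=du$ and set $\iota_u:=\iota+i\iota_*v$. Then $\iota_u$ is a Lagrangian immersion which embeds each $B_x$, and $|\iota_u-\iota|\leq C\varrho\nn u$. If $\iota$ is exact then so is $\iota_u$, with primitive
\begin{equation}\label{eq:beta}
\beta_u=\beta+\tfrac12\omega(\iota,\iota_u-\iota)-u .
\end{equation}
The phase of $\iota_u$ is $\theta+\Delta u+Q(u)$, where $Q(0)=0$ and
\begin{equation}\label{eq:Q}
[Q(u)-Q(u')]_0\leq C(\nn u+\nn{u'})\nn{u-u'} .
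\end{equation}
The constants depend only on the dimension and on the $C_j$.
\end{lemma}
\begin{proof}
Put $V=i\iota_*v$. Extending $\iota_*$ complex-linearly, we have $d\iota_u=\iota_*\circ(\mathrm{Id}-h_v+i\nabla v)$. Moreover $\omega(V,d\iota)=-v^\flat$ and $\omega(V,dV)=h(v,v,\cdot)$, so
\[
\iota_u^*\lambda=\iota^*\lambda+\tfrac12d\,\omega(\iota,V)+\omega(V,d\iota)+\tfrac12\omega(V,dV)
=\iota^*\lambda+d\big(\tfrac12\omega(\iota,V)-u\big).
\]
Thus $\iota_u$ is Lagrangian and \eqref{eq:beta} holds. The phase changes by $\Imag\operatorname{tr}\log(\mathrm{Id}-h_v+i\nabla v)$. Since $h_v$ is real, the linear part of this expression is $\Delta u$. The remainder is a smooth function of $(du,\nabla du)$ vanishing to second order, with uniformly bounded coefficients after dilation by $\varrho(x)^{-1}$. This gives \eqref{eq:Q}.
\end{proof}

The equation $\Delta u+Q(u)=e$ is elliptic when $\nn u$ is small. If $e$ is smooth then so is $u$, and $\varrho^{-1}[du]_k$ is locally controlled by $\nn u+[e]_{k-1}$.

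\begin{lemma}\label{l:fixed}
Let $W$ be a function with $0<W\leq K$ and let $\chi$ be a smooth function with $[\chi]_0\leq K$. Let $\mathcal Y$ be the Banach space of functions vanishing outside $\supp\chi$ with $\|f\|:=\sup[f]_0/W<\infty$. Suppose $\PP$ is a linear operator on $\mathcal Y$ such that
\[
\nn{\PP f}\leq KW^{1/2}\|f\|\ \text{ near }\supp\chi,\qquad \|\chi(\Delta\PP f-f)\|\leq\tfrac12\|f\| .
\]
There is $\epsilon_0>0$, depending only on $K$, the dimension and the $C_j$, with the following property. If $\|\chi e\|\leq\epsilon_0$, there is $f$ with $\|f\|\leq4\|\chi e\|$ such that $u=\PP f$ solves $\Delta u+Q(u)=e$ on $\{\chi=1\}$.
\end{lemma}
\begin{proof}
By \eqref{eq:Q}, the map $f\mapsto\chi\,(e+f-\Delta\PP f-Q(\PP f))$ has Lipschitz constant at most $3/4$ on the ball of radius $4\|\chi e\|$. It therefore preserves this ball and has a fixed point.
\end{proof}

We take $\chi\equiv1$ except in Section \ref{s:susp}.

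\subsection{Planar ends}
Let $\Sigma$ be a closed connected oriented $n$-manifold. For smooth functions of $y\in\R^n$ and $r=|y|$, the notation $O(r^a)$ includes the bounds $O(r^{a-k})$ on all derivatives of order $k$.

\begin{definition}
A \textit{model} on $\Sigma$ is a Lagrangian immersion $\iota:\Sigma\setminus P\to\C^n$, with $P$ finite, such that each $p\in P$ has a chart $w$ centred at $p$ in which
\[
\iota=b+Ay+O(r^{1-\gamma}),\qquad y=w/|w|^2,
\]
for some $b\in\C^n$, $A\in\mathrm U(n)$ and $\gamma>1$. The end at $p$ is \textit{flat} if the error term vanishes near $p$.
\end{definition}

Models with $P\neq\emptyset$ are asymptotically conical Lagrangian conifolds in the sense of \cite{P1}. Replacing $y$ by $y+O(1)$ does not change the diffeomorphism type of the manifold obtained by filling in the puncture. We will use this freely.

Let $\Gamma$ be the fundamental solution of $\Delta_0$ on $\R^n$ which decays at infinity. We recall two elementary estimates:
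\begin{equation}\label{eq:newton}
\begin{aligned}
|f|\leq r^{-\gamma},\ \ 2<\gamma<n&\ \Longrightarrow\ |\Gamma*f|\leq Cr^{2-\gamma},\\
|f|\leq(1+r)^{-\gamma},\ \ n<\gamma<n+1&\ \Longrightarrow\ |\Gamma*f-(\textstyle\int f)\Gamma|\leq Cr^{2-\gamma}\ \ (r\geq1).
\end{aligned}
\end{equation}

\begin{lemma}\label{l:end}
An end of a model with constant phase $\Theta$ can be written as $b+A(y+i\nabla F(y))$, with $\det A=e^{i\Theta}$ and $F=a\Gamma+O(r^{5/4-n})$ for some $a\in\R$.
\end{lemma}
\begin{proof}
Orthogonal projection writes the end as the graph of $\nabla F=O(r^{1-\gamma})$. The eigenvalues $\mu_k$ of $D^2F$ satisfy $\sum\arctan\mu_k=0$, so $\Delta_0F=O(r^{-3\gamma})$. Extend $F$ smoothly over $\R^n$. The function $F-\Gamma*\Delta_0F$ is harmonic and its gradient tends to zero, so it is a constant, which we discard. By \eqref{eq:newton} and Schauder estimates we may replace $\gamma$ by any $\gamma'\in(2,n)$ with $\gamma'\leq3\gamma$. After finitely many steps $3\gamma\geq n+3/4$, and the second estimate in \eqref{eq:newton} applies.
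\end{proof}

We call $a$ the \textit{flux} of the end. For an SL end it is the integral of a primitive of $\Imag\Omega$ over a cross-section. Indeed, by Stokes' theorem that integral does not depend on the cross-section, and over $\{|y|=r\}$ it equals $\int\partial_rF+o(1)$ as $r\to\infty$.

\subsection{The Laplace operator}

\begin{lemma}\label{l:barrier}
Let $\iota:L\to\C^n$ be a proper graded Lagrangian immersion and let $p_1,\dots,p_k\in\C^n$. Put $\rho_i=(1+|\iota-p_i|^2)^{1/2}$. Assume that $\varrho=\min\rho_i$ is a scale function and that $[\theta]_1\leq\epsilon W$, where $W=\varrho^{1/2-n}$. If $\epsilon$ is small, depending only on $n$, $k$ and the $C_j$, then:
\begin{enumerate}
\item $\Delta$ has a right inverse $G$ with $[Gf]_2\leq C\varrho^2W\|f\|$;
\item there is $u$ with $[u]_2\leq C\epsilon\varrho^2W$ such that $\iota_u$ is SL.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu=5/2-n<0$. Then
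\[
\Delta\rho_i^\nu=\nu\rho_i^{\nu-2}\Big(n+\langle\vec H,\iota-p_i\rangle+(\nu-2)\frac{|(\iota-p_i)^\top|^2}{\rho_i^2}\Big)
\leq\tfrac\nu2\rho_i^{\nu-2}+|\nu|\rho_i^{\nu-1}|\vec H| .
\]
Since $\varrho|\vec H|\leq C\epsilon$, we get $\Delta\sum\rho_i^\nu\leq\frac\nu4W$. Solve Dirichlet problems on an exhaustion of $L$. The maximum principle and Schauder estimates give (1), and Lemma \ref{l:fixed} with $\PP=G$ gives (2).
\end{proof}

\begin{lemma}\label{l:linear}
Let $N$ be an SL model with ends $E_1,\dots,E_l$, and use the scale function $\rho=(1+|\iota|^2)^{1/2}$.
\begin{enumerate}
\item For $c\in\R^l$ there is a unique harmonic function $H_c$ tending to $c_j$ on $E_j$. It satisfies $\nn{H_c}\leq C|c|\rho^{-n}$.
\item Suppose $[f]_0\leq\rho^{-n-1/2}$, and that $q\in\R^l$ satisfies $|q|\leq1$ and $\sum q_j=\int_Nf$. Then $\Delta u=f$ has a solution, depending linearly on $(f,q)$, such that $\nn u\leq C\rho^{-n}$ and, for some constants $c_j$,
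\[
[u-c_j-q_j\Gamma]_2\leq Cr^{3/2-n}\quad\text{on }E_j .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
On each end the metric is Euclidean up to $O(r^{-n})$. For $f$ as in (2) this gives $[\Delta_0Gf]_0\leq Cr^{-n-1/2}$. By \eqref{eq:newton}, $Gf$ has the stated expansion with $c_j=0$ and with some coefficients $q_j'$. The divergence theorem gives $\sum q_j'=\int f$.

Choose $\chi_c$ smooth and equal to $c_j$ far out on $E_j$, and set $H_c=\chi_c-G\Delta\chi_c$. This proves (1). The coefficients $q_j(c)$ of $\Gamma$ in $H_c$ satisfy $\sum q_j(c)=0$ and $\sum c_jq_j(c)=\int|\nabla H_c|^2$. Thus the kernel of $c\mapsto q(c)$ consists of the constant vectors, and its image is $\{\sum q_j=0\}$. Adding a suitable $H_c$ to $Gf$ proves (2).
\end{proof}

\section{Special Lagrangian models}\label{s:models}

Our aim in this section is to construct an exact SL model on $\Sigma$ with embedded lift. We are free to add ends, since this does not change $\Sigma$.

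\subsection{Attaching Lawlor necks}\label{ss:lawlor}
Let $\Pi=A\R^n$ and $\Pi'=A\operatorname{diag}(e^{i\alpha_k})\R^n$, where $A\in\mathrm{SU}(n)$, $\alpha_k\in(0,\pi)$ and $\sum\alpha_k=\pi$. With suitable orientations these are transverse SL planes. For fixed $\Pi$, such planes $\Pi'$ form a nonempty open set of SL planes. Lawlor \cite{Law} constructed an embedded SL model on $\Sph^n$ with two ends, asymptotic to $\Pi$ and $\Pi'$. Its two fluxes are nonzero and opposite \cite[Example 6.11]{JV}. It is parametrized by $\Sph^{n-1}\times\R$, asymptotically in polar coordinates on both planes. We call it a \textit{Lawlor neck}.

The next lemma is a version of a gluing theorem of Pacini \cite{P2}; see also \cite{AP}. We include the proof because we need the estimates.

\begin{lemma}\label{l:attach}
Let $N$ be an SL model on $\Sigma$ and let $z_1,\dots,z_k\in N$ be distinct. For each $i$ fix a Lawlor neck $N_i$ asymptotic to $T_{z_i}N$ and to another plane $\Pi_i$. For small $\epsilon$ there is an SL model $N_\epsilon$ on $\Sigma$, exact if $N$ is, whose asymptotic planes are those of $N$ together with the planes $\iota(z_i)+\Pi_i$. As $\epsilon\to0$:
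\begin{enumerate}
\item $N_\epsilon$ converges smoothly to $N$ away from the $z_i$, and its ends are asymptotic to their planes uniformly in $\epsilon$;
\item after dilation by $\epsilon^{-1}$ about $\iota(z_i)$, the $i$-th neck converges smoothly to $N_i$;
\item for each small $r$, the part $B_i(r)$ of $N_\epsilon$ which replaces the ball of radius $r$ about $z_i$ is eventually embedded.
\end{enumerate}
\end{lemma}
\begin{proof}
Dilate by $\epsilon^{-1}$ and let $p_i=\epsilon^{-1}\iota(z_i)$. Near $z_i$ the dilated model is a gradient graph over its tangent plane, with Hessian of size $\epsilon r$. The corresponding end of $p_i+N_i$ is a gradient graph with Hessian $O(r^{-n})$. Interpolate the two potentials on $\Lambda\leq r\leq2\Lambda$, where $\Lambda=\epsilon^{-1/(n+1)}$. This replaces a ball by a punctured ball. Both are simply connected with simply connected boundary, so exactness is preserved.

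The function $\varrho$ of Lemma \ref{l:barrier} is a scale function with constants independent of $\epsilon$. The phase is supported in the interpolation regions, where $[\theta]_1\leq C\Lambda^{-n}\leq C\Lambda^{-1/2}W$. Lemma \ref{l:barrier} gives an SL normal graph with $\nn u\leq C\Lambda^{-1/2}\varrho^{1/2-n}$. This proves (1) and (2). At every scale, $B_i(r)$ is $C^1$-close either to part of $N_i$ or to part of two transverse planes away from their intersection. This proves (3).
\end{proof}

\begin{corollary}\label{c:block}
There is an SL model $N_*$ on $\Sph^n$ with three ends, one of which is the graph over $\R^n$ of $\nabla F_*$ with $F_*=O(r^{5/4-n})$.
\end{corollary}
\begin{proof}
The group $\mathrm{SU}(n)$ acts transitively on SL planes. We can thus apply Lemma \ref{l:attach} to $N=\R^n$ with two necks whose fluxes along $\R^n$ are $1$ and $-a$, for $a\in[\frac12,2]$. For fixed $\epsilon$ the solution depends continuously on $a$. By Stokes' theorem and Lemma \ref{l:attach}(2), the flux of the end $\R^n$ is $\epsilon^n(1-a+o(1))$. It therefore vanishes for some $a$, and Lemma \ref{l:end} applies.
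\end{proof}

We fix $N_*$ once and for all, and call this end its \textit{main end}.

\subsection{Changing the phase}
The main end of $N_*$ has no flux, so small copies of $N_*$ can be inserted into any Lagrangian at little cost. Deforming a copy slightly turns it into a source of either sign for the phase equation. Many copies then act as a distributed source, much as small holes do in the homogenization theory of Cioranescu and Murat \cite{CMu}. This lets us change the phase by an amount which does not depend on the geometry.

\begin{prop}\label{p:step}
There is $\eta>0$, depending only on $n$, with the following property. Let $\iota:L\to\C^n$ be an exact graded model on $\Sigma$ with flat ends, and let $\psi\in C_c^\infty(L)$ satisfy $|\psi|\leq\eta$. Then there is an exact graded model on $\Sigma$, with at least two ends, whose phase $\theta'$ is constant near each puncture and satisfies $\sup|\theta'|\leq\sup|\theta+\psi|$.
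\end{prop}
\begin{proof}
We will choose large constants $D,\Lambda$, then a small $\tau$, then a small $\eta\leq\Lambda^{-n}$, all depending only on $n$. Finally we choose a small length $d$. In this proof $C$ depends only on $n$, $C'$ may depend on everything except $d$, and $o(1)$ refers to $d\to0$.

\smallskip
\textit{Step 1: inserting copies of $N_*$.} If $L$ is compact, put $L_0=L$, $\xi=0$ and $\rho=1$. Otherwise choose a smooth $\xi:L\to[0,1]$ which vanishes near $\supp\psi$ and equals $1$ outside a nonempty compact set $L_0$. Choose also a smooth $\rho\geq1$, equal to $1$ near $L_0$ and to $|\iota|$ far out. Set
\[
\delta=\tau d\,e^{-\xi/\sqrt d},\qquad\varphi=(\delta/d)^n,\qquad\varphi_0=\tau^ne^{-n/\sqrt d}.
\]
Then $\delta$ varies by a factor $1+o(1)$ over distances of order $Dd$. Moreover $\varphi\geq\varphi_0$, with equality outside $L_0$, and $\varphi_0$ decays faster than any power of $d$.

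Let $\{x_j\}$ be a maximal $d$-separated subset of $L_0$. Write $\delta_j,\varphi_j,\psi_j,\Theta_j$ for the values of $\delta,\varphi,\psi,\theta+\psi$ at $x_j$. Let $A_j$ be $e^{i\psi_j/n}$ times an oriented orthonormal frame of $L$ at $x_j$, so that $\det A_j=e^{i\Theta_j}$. Near $x_j$ we have
\[
\iota=\iota(x_j)+A_j(y+i\nabla T_j(y)),\qquad T_j=-\tfrac12\tan(\psi_j/n)r^2+(\text{terms of order}\geq3),
\]
where $r=r_j=|y|$. On $\Lambda\delta_j\leq r\leq2\Lambda\delta_j$, use $\zeta(r/\Lambda\delta_j)$ to interpolate between $\delta_j^2F_*(y/\delta_j)$ and $T_j$. Replace the ball $r<\Lambda\delta_j$ by $\iota(x_j)+\delta_jA_jN_*$, with its main end truncated. We call this piece the $j$-th \textit{block}, and the complement of all blocks the \textit{sheet}. As in Lemma \ref{l:attach}, the result is an exact graded model $\tilde\iota$ on $\Sigma$. Let $\tilde\theta$ be its phase and $\Delta$ its Laplacian.

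Define $\theta'$ to be $\Theta_j$ on the $j$-th block and $\theta+\psi$ on the sheet, interpolating with $\zeta(r/\Lambda\delta_j)$. It has the properties in the statement. We will solve $\Delta u+Q(u)=\theta'-\tilde\theta$.

\smallskip
\textit{Step 2: weights.} On the sheet let $s=\min(d,\operatorname{dist}(\cdot,\{x_j\}))$ and put
\[
\varrho=s\rho,\qquad W_\inn=(\delta/s)^{n+1/2}\rho^{1/2-n},\qquad W_\out=\varphi\,(d/s)^{n-1/2}\rho^{1/2-n}.
\]
On the $j$-th block let $\rho_*=(1+|z|^2)^{1/2}$ for $z\in N_*$, and put $\varrho=\delta_j\rho_*$, $W_\inn=\rho_*^{-n-1/2}$, $W_\out=0$. Let $W=W_\inn+W_\out$. For small $d$, $\varrho$ is a scale function whose constants depend only on $n$, and $W\leq C$. On the sheet
\begin{equation}\label{eq:ratio}
W_\out/W_\inn=s/\sqrt{\delta d},\qquad W_\out\leq\tau^{1/2}.
\end{equation}

The error $\theta'-\tilde\theta$ vanishes on the blocks. In the interpolation regions its local norm is at most $C\Lambda^{-n-3/4}+C\eta+o(1)$, while $W$ is comparable to $\Lambda^{-n-1/2}$. Elsewhere it equals $\psi$, and $W\geq\tau^n$ near $\supp\psi$. Hence
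\begin{equation}\label{eq:initial}
\|\theta'-\tilde\theta\|\leq C\Lambda^{-1/4}+C\eta(\Lambda^{n+1/2}+\tau^{-n})+o(1).
\end{equation}

\smallskip
\textit{Step 3: splitting the source.} Choose functions $\chi_j\geq0$ with derivatives bounded at scale $d$, such that $\sum\chi_j\leq1$ with equality over $L_0$. We take $\chi_j=1$ on the $j$-th block and on $\{r_j\leq d/4\}$, and $\chi_j=0$ outside $\{r_j\leq2d\}$. Given $f$ with $\|f\|\leq1$, write
\[
f=\sum_j(f_j^\inn+f_j^\out)+f_\infty,\qquad f_j^\inn=\zeta\big(r_j/\sqrt{\delta_jd}\big)f,\quad f_j^\inn+f_j^\out=\chi_jf .
\]
Here and below, cut-off functions of $r_j$ are extended as constants over the $j$-th block. By \eqref{eq:ratio},
\[
[f_j^\inn]_0\leq CW_\inn,\qquad[f_j^\out]_0\leq C\varphi_j(d/r_j)^{n-1/2},\qquad[f_\infty]_0\leq C\varphi_0\rho^{1/2-n}.
\]
Set $q_j=\int f_j^\out\,dy$, so that $|q_j|\leq C\delta_j^n$. Let $\zeta_j=\zeta(8r_j/d)$ and $k_j=\Delta_0(\zeta_j\Gamma)$ for $r_j>0$. The function $k_j$ is supported in $d/8\leq r_j\leq d/4$.

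\smallskip
\textit{Step 4: the inner solutions.} Regard $f_j^\inn$ as a function on $\delta_jN_*$. We apply Lemma \ref{l:linear}(2) after rescaling, prescribing the coefficient of $\Gamma$ on the main end and compensating on a second end. Subtracting a constant, we obtain a solution $U_j$ of the Poisson equation on $\delta_jN_*$ with source $f_j^\inn$ such that
\[
\nn{U_j}\leq C(\delta_j/\varrho)^n,\qquad[U_j+q_j\Gamma]_2\leq Cr^2(\delta_j/r)^{n+1/2}\ \text{ on the main end}.
\]
In particular $\nn{\zeta_jU_j}\leq CW^{1/2}$.

On the block, the metric of $\tilde\iota$ is that of $\delta_jN_*$. On $\Lambda\delta_j\leq r\leq d/4$ it differs from $1+\tan^2(\psi_j/n)$ times that metric by at most $C(\delta_j/r)^n+C'r$. Now
\[
(\delta_j/r)^{2n}\leq C\Lambda^{-1}W_\inn,\qquad r(\delta_j/r)^n\leq Cd\,W_\out .
\]
Where $\zeta_j$ is not constant we have $W_\inn\leq C\tau^{1/2}W$. Therefore
\begin{equation}\label{eq:inner}
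[\Delta(\zeta_jU_j)-f_j^\inn+q_jk_j]_0\leq\big(C(\Lambda^{-1}+\tau^{1/2}+\eta)+o(1)\big)W .
\end{equation}
The functions $\zeta_jU_j$ have disjoint supports.

\smallskip
\textit{Step 5: the outer solutions.} In the coordinate $y$ about $x_j$ put
\[
V_j=\zeta(r/Dd)\,(\Gamma*f_j^\out-q_j\Gamma)+q_j\zeta_j\Gamma .
\]
Near $x_j$ this equals $\Gamma*f_j^\out$. For $r\geq4d$ we have $|\Gamma*f_j^\out-q_j\Gamma|\leq C\varphi_jd^2(d/r)^{n-1}$. Together with \eqref{eq:newton}, this gives $[V_j]_2\leq C\varrho^2W_\out$ on the whole sheet and
\[
\Delta_0V_j=f_j^\out+q_jk_j+e_j,\qquad[e_j]_0\leq C\varphi_jD^{-n-1}.
\]
At any point at most $CD^n$ of the $V_j$ are nonzero, so $[\sum e_j]_0\leq CD^{-1}W$. On $\supp V_j$ the metric of $L$ is Euclidean up to $C\eta+o(1)$.

Let $Z=1-\sum_j\zeta(r_j/2\Lambda\delta_j)$ and $V=\sum V_j$. On $\supp Z$ the immersions $\tilde\iota$ and $\iota$ agree. The derivatives of $Z$ are supported where $W_\out\leq C\Lambda\tau^{1/2}W_\inn$, by \eqref{eq:ratio}. Hence $\nn{ZV}\leq CD^nW_\out\leq CD^n\tau^{1/4}W^{1/2}$ and
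\begin{equation}\label{eq:outer}
\Big\|\Delta(ZV)-\sum_j(f_j^\out+q_jk_j)\Big\|\leq CD^{-1}+CD^n(\Lambda\tau^{1/2}+\eta)+o(1).
\end{equation}

\smallskip
\textit{Step 6: the exterior solution.} If $L$ is compact then $f_\infty=0$ and we put $V_\infty=0$. Otherwise we use the fact that, on an asymptotically conical manifold, the Laplacian is an isomorphism between weighted Sobolev spaces for every growth rate in $(2-n,0)$; see \cite[Section 2.1]{P1}. Take the rate $11/4-n$. The H\"older norm of $f_\infty$ at scale $\rho$ is at most $C'd^{-1/2}\varphi_0\rho^{1/2-n}$. By Sobolev embedding and Schauder estimates we obtain a solution $V_\infty$ of the Poisson equation on $L$ with source $f_\infty$ and
\[
\varrho^{-2}[V_\infty]_2\leq C'd^{-3}X\rho^{3/4-n},\qquad X:=\varphi_0(d/s)^2 .
\]
On the sheet $s\geq d\varphi_0^{1/n}$, so $X\leq\varphi_0^{1/3}$. Also $X\leq W\rho^{n-1/2}$. Taking the geometric mean of these two bounds gives
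\[
\nn{ZV_\infty}\leq C'd^{-3}\varphi_0^{1/6}W^{1/2}=o(1)W^{1/2}.
\]
The function $\Delta(ZV_\infty)-f_\infty$ is supported where $Z$ is not constant. There $W\geq1/C'$, so its norm is at most $C'd^{-3}\varphi_0^{1/3}=o(1)$.

\smallskip
\textit{Step 7: conclusion.} Define $\PP f=\sum\zeta_jU_j+Z(V+V_\infty)$. The terms $q_jk_j$ in \eqref{eq:inner} and \eqref{eq:outer} cancel. With the constants chosen in the stated order, $\PP$ satisfies the hypotheses of Lemma \ref{l:fixed} with $K$ depending only on $n$, and \eqref{eq:initial} is at most $\epsilon_0$. We obtain an exact immersion $\tilde\iota_u$ with phase $\theta'$. On every end $\nn u\leq CW^{1/2}$ decays at least like $r^{1/4-n/2}$, and $n/2-1/4>1$. By elliptic regularity $\tilde\iota_u$ is a model.
\end{proof}

Because $\eta$ is universal we can iterate in small steps, in the spirit of Nash \cite{Nash}.

\begin{prop}\label{p:exist}
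If $T\Sigma\otimes\C$ is trivial then there is an exact SL model on $\Sigma$ with at least two ends.
\end{prop}
\begin{proof}
The Gromov--Lees theorem \cite{Gr}, \cite{Lees}, \cite{EM} states that every complex trivialization of $T\Sigma\otimes\C$ is homotopic to the complexified differential of an exact Lagrangian immersion $\Sigma\to\C^n$. Multiplying one component by a function, we can choose the trivialization to have positive determinant on oriented frames. The immersion can then be graded. It is a model with no ends.

Suppose we have an exact graded model with flat ends and compactly supported phase, and let $a=\sup|\theta|$. If $a\leq\eta$, Proposition \ref{p:step} with $\psi=-\theta$ concludes the proof. Otherwise take $\psi=-\eta\theta/a$. We obtain a model with $\sup|\theta'|\leq a-\eta$, each of whose ends has some constant phase $\Theta$.

Write such an end as in Lemma \ref{l:end} and cut off $F$ at a large radius. This changes the phase arbitrarily little. Further out, replace $b+Ay$ by $b+e^{i\alpha(r)}Ay$, where $\alpha$ passes monotonically from $0$ to $-\Theta/n$ and $|r\alpha'|$ is small. This is a Lagrangian immersion with phase $\Theta+n\alpha+\arctan(r\alpha')$. The ends are simply connected, so exactness is preserved. We now have a model with flat ends, compactly supported phase and $\sup|\theta|\leq a-\eta/2$. The process stops after finitely many steps.
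\end{proof}

\subsection{Separating the sheets}
Let $(\iota,\beta)$ be an exact SL model with asymptotic affine planes $\Pi_j$. By Lemma \ref{l:end}, on the $j$-th end $\beta$ is asymptotic to a primitive $\beta_j$ of $\lambda|_{\Pi_j}$.

\begin{definition}\label{d:sep}
The model is \textit{separated} if:
\begin{enumerate}
\item the planes $\Pi_j$ are pairwise transverse;
\item the lift $(\iota,\beta)$ is injective;
\item for $j\neq k$, $\beta_j\neq\beta_k$ at the point $\Pi_j\cap\Pi_k$.
\end{enumerate}
\end{definition}

Condition (2) is generic among Lagrangians, but SL models have only finitely many moduli. We will add ends until these moduli suffice.

\begin{prop}\label{p:sep}
If $T\Sigma\otimes\C$ is trivial then there is a separated model on $\Sigma$ with at least two ends.
\end{prop}
\begin{proof}
\textit{Step 1: transverse planes.} Start with the model of Proposition \ref{p:exist}. Move each end by the flow of a traceless Hermitian quadratic Hamiltonian, cut off so as to vanish on a large ball. Far out this rotates the end by a chosen small element of $\mathrm{SU}(n)$, and it creates a small compactly supported phase. Lemma \ref{l:barrier} restores the SL condition without moving the planes. Generic rotations give an exact SL model $N$ satisfying (1). For such a model the set
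\[
\mathcal D(N)=\{(x,x'):x\neq x',\ \iota(x)=\iota(x')\}
\]
is compact.

\smallskip
\textit{Step 2: harmonic functions separating double points.} Let $\mathcal G(\cdot,z):N\to(0,\infty]$ be the positive Green function with pole $z$ which decays at infinity. A pair $(x,x')$ is separated by $\mathcal G(\cdot,x)$, and so are all nearby pairs. Hence there are $z_1,\dots,z_k$ such that every pair in $\mathcal D(N)$ is separated by some $\mathcal G(\cdot,z_i)$. Apply Lemma \ref{l:attach} at these points, choosing the new planes generically so that (1) still holds. Let $H_i$ be the harmonic function on $N_\epsilon$ which tends to $1$ on the $i$-th new end and to $0$ on all others. We claim that, for small $\epsilon$, every pair in $\mathcal D(N_\epsilon)$ is separated by some $H_i$.

Fix $x_0\in N\setminus\{z_1,\dots,z_k\}$ and put $u_i=H_i/H_i(x_0)$. By Harnack's inequality, along a subsequence $u_i$ converges to a positive harmonic function on $N\setminus\{z_1,\dots,z_k\}$. The barrier of Lemma \ref{l:barrier} shows that the limit decays at infinity. For $j\neq i$, the maximum of $u_i$ over $B_j(r)$ is attained on $\partial B_j(r)$. Thus $u_i$ is uniformly bounded on $B_j(r)$, and the singularity of the limit at $z_j$ is removable. By B\^ocher's theorem the limit is a positive multiple of $\mathcal G(\cdot,z_i)$. Since $H_i\leq1$, the minimum of $u_i$ over $B_i(r)$ is attained on $\partial B_i(r)$. Its limit therefore tends to infinity as $r\to0$.

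Suppose that pairs $(x_\epsilon,x'_\epsilon)\in\mathcal D(N_\epsilon)$ are separated by no $H_i$, along a sequence $\epsilon\to0$. By (1) their images stay bounded. Say that a sequence tends to $z_i$ if it eventually lies in each $B_i(r)$. We may then assume $x_\epsilon\to x$ and $x_\epsilon'\to x'$ in $N$. Lemma \ref{l:attach}(1) and (3) show that $x\neq x'$. If $x=z_i$ then $u_i(x_\epsilon)\to\infty$ while $u_i(x'_\epsilon)$ stays bounded, and similarly if $x'=z_i$. Otherwise $(x,x')\in\mathcal D(N)$, and this pair is separated by the limit of some $u_i$. In each case we have a contradiction. We fix a small $\epsilon$ and rename $N_\epsilon$ as $N$.

\smallskip
\textit{Step 3: a generic deformation.} Let $l$ be the number of ends of $N$. For small $c\in\R^l$ the implicit function theorem solves $u=H_c-GQ(u)$, with $G$ as in Lemma \ref{l:barrier}. We obtain a smooth family of exact SL models $\iota_c=\iota_{u(c)}$ with the same asymptotic planes, and $u(c)=H_c+O(|c|^2)$. By \eqref{eq:beta}, $\beta_j$ is replaced by $\beta_j-c_j$. Hence (3) holds for almost every $c$.

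For small $c$ all double points of $\iota_c$ lie near $\mathcal D(N)$. Fix $(x,x')\in\mathcal D(N)$. In suitable unitary coordinates the two sheets near $x$ and $x'$ are graphs $y+i\nabla S(y,c)$ and $y+i\nabla S'(y,c)$. Normalize the potentials by $\beta=\frac12y\cdot\nabla S-S$, and likewise for $S'$. The lifts of the two sheets meet exactly where $S-S'$ and $\nabla_y(S-S')$ both vanish.

For any variation, $\dot\beta-\frac12\omega(\iota,\dot\iota)$ is independent of the parametrization. It equals $-\dot S$ in the graph parametrization and $-\dot u$ in that of \eqref{eq:beta}. By Step 2, some partial derivative $\partial_{c_i}(S-S')$ is therefore nonzero at the double point for $c=0$. Locally $\{S=S'\}$ is then a graph $c_i=\phi(y,c')$, where $c'$ denotes the other parameters. The lifts can meet only if $c_i$ is a critical value of $\phi(\cdot,c')$. By the theorems of Sard and Fubini this happens only for a null set of parameters. Finitely many such neighbourhoods cover $\mathcal D(N)$, so (2) holds for almost every small $c$.
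\end{proof}

\section{Shrinking a model along a ray}\label{s:susp}

\begin{definition}\label{d:link}
An \textit{isolated SL singularity} in $\C^m$ is a properly embedded SL submanifold $L$ of a punctured ball about $0$, of finite volume, whose closure contains $0$ and is not a smooth submanifold there. Suppose $L$ meets all small spheres about $0$ transversally. The intersections are then mutually diffeomorphic, and we call any of them the \textit{link}.
\end{definition}

The closure of $L$ defines an integral current without boundary in the ball. It is calibrated, hence area-minimizing.

\begin{theorem}\label{thm:susp}
Let $N$ be a separated model on $\Sigma$ with $l\geq2$ ends, asymptotic to planes parallel to $A_j\R^n$. Then there is an isolated SL singularity in $\C\times\C^n$ with link $\Sigma$. Its unique tangent cone is the union of the planes $\R\times A_j\R^n$, each with multiplicity one.
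\end{theorem}

The proof occupies this section. We write points of $\C\times\C^n$ as $(t+is,z')$. Constants depend on $N$ but not on the small parameter $\epsilon$, unless this is indicated.

\subsection{The approximate solution}
By Lemma \ref{l:end}, on the $j$-th end of $N$ we can write
\[
\iota=A_j(y+i\nabla S_j),\qquad\beta=\tfrac12y\cdot\nabla S_j-S_j,\qquad S_j=c_j+b_j\cdot y+F_j,
\]
with $A_j\in\mathrm{SU}(n)$, $b_j\in\R^n$ and $F_j=O(|y|^{2-n})$. The asymptotic plane is $A_j(y+ib_j)$, and $\beta_j=-c_j-\frac12b_j\cdot y$.

Set $\delta(t)=\epsilon t^2$. For $t>0$ and $x\in N$ define
\[
\Phi(t,x)=\big(t-2i\delta\delta'\beta(x),\ \delta\,\iota(x)\big).
\]
This is Lagrangian because $d\beta=\iota^*\lambda$. On the $j$-th end, in the coordinates $(t,Y)$ with $Y=\delta y$, it is the gradient graph over $\R\times A_j\R^n$ of
\[
U_j=\delta^2S_j(Y/\delta)=\epsilon^2c_jt^4+\epsilon t^2\,b_j\cdot Y+\delta^2F_j(Y/\delta).
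\]
We complete the first two terms to a harmonic polynomial on $\R\times\R^n$:
\[
V_j=\epsilon^2c_j\Big(t^4-\frac6nt^2|Y|^2+\frac{3|Y|^4}{n(n+2)}\Big)+\epsilon\,b_j\cdot Y\Big(t^2-\frac{|Y|^2}{n+2}\Big).
\]
Let $r_*(t)=\epsilon^{1/2}t^{3/2}$. Put $\zeta_*=\zeta(|Y|/r_*)$ for $t>0$ and $\zeta_*=0$ for $t\leq0$. The approximate solution $\Psi:M\to\C^m$ is the union of the following pieces, truncated at distance $10$ from the origin.
\begin{itemize}
\item The \textit{core} is $\Phi$, with the regions $|Y|>r_*$ removed from the ends.
\item The $j$-th \textit{sheet} is the gradient graph of $V_j+\zeta_*(U_j-V_j)$ over the set of $(t,Y)\neq0$ with $t\leq0$ or $|Y|\geq r_*$.
\end{itemize}
Thus the sheets are joined along the positive $t$-axis only. We will work well away from the truncation. On $M$ define
\[
R=|\Psi|,\qquad\sigma=\epsilon R,\qquad\rho=\big(\delta^2+|z'|^2+\min(t,0)^2\big)^{1/2},
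\]
\[
W=\sigma^{9/4}(\rho/R)^{-17/8}.
\]
We have $\sigma/C\leq\rho/R\leq C$, so $W\leq C\sigma^{1/8}$. On the core and on $\supp\zeta_*$ we have $\rho/R\leq C\sigma^{1/2}$, so $W\geq\sigma^{19/16}/C$ there.

\begin{lemma}\label{l:approx}
For small $\epsilon$, $\rho$ is a scale function with constants independent of $\epsilon$. Every tangent plane of $\Psi$ is within $C\sigma^{1/2}$ of a plane $\R\partial_t\oplus\Pi$ with $\Pi\subset\C^n$. Moreover
\[
[\theta]_1+|t\partial_t\theta|\leq C\sigma^{5/16}W,\qquad[ds]_1\leq C\sigma,
\]
where $\partial_t$ is taken at fixed $x$ on the core and at fixed $Y$ on the sheets.
\end{lemma}
\begin{proof}
Let $\rho_N=(1+|\iota|^2)^{1/2}$. On the core $\rho$ is comparable to $\delta\rho_N$, and $\rho_N\leq C\sigma^{-1/2}$. Also $|\beta|\leq C\rho_N$ and $|\delta'|\leq C\sigma$. After dilation by $\rho^{-1}$, the core is therefore within $C\sigma^{1/2}$ of a dilate of $\R\times N$ in every $C^k$ norm, and $[ds]_1\leq C\sigma$.

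To compute the phase, write $\iota=\sum w_a\iota_*e_a$ with $e_a$ an oriented orthonormal frame of $N$ and $w_a\in\C$. Then $e_a\beta=-\frac12\Imag w_a$, and
\[
\Omega(\partial_t\Phi,\delta^{-1}e_1\Phi,\dots,\delta^{-1}e_n\Phi)=1-2i(\delta\delta')'\beta-i\delta'^2\sum_aw_a\Imag w_a .
\]
Here $|\Imag w|\leq C$ and $|w|\leq\rho_N$. The coefficients $(\delta\delta')'$ and $\delta'^2$ are constant multiples of $\epsilon^2t^2$. So $[\theta]_1+|t\partial_t\theta|\leq C\sigma^2\rho_N\leq C\sigma^{3/2}$ on the core.

On the sheets the Hessian of $V_j$ is bounded by $C\sigma$ at scale $R$. On $r_*\leq|Y|\leq2r_*$ we have, for each $k$,
\[
\rho^{-2}[U_j-V_j]_k\leq C\big(\epsilon\rho+\sigma^2+(\delta/\rho)^n\big)\leq C\sigma^{3/2},
\]
because $n\geq3$. Applying $t\partial_t$ to these functions or to $\zeta_*$ preserves the bounds. The phase of a gradient graph is the Laplacian of the potential up to terms cubic in the Hessian, and $\Delta_0V_j=0$. Hence $[\theta]_1+|t\partial_t\theta|$ is at most $C\sigma^{3/2}$ on $\supp\zeta_*$, and at most $C\sigma^3$ on the rest of the sheets. Comparison with the lower bounds for $W$ gives the estimate for $\theta$. The remaining claims follow on the sheets from the bound $C\sigma$ on the Hessian of the potential.
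\end{proof}

\subsection{The exact solution}
For $\kappa>0$ consider the thin region $\TT=\{t>0,\ \rho<\kappa t\}\subset M$ and the functions $B_a=t^a\rho^{-1/8}$. For small $\epsilon$, $\TT$ contains the core and $\supp\zeta_*$. On $\TT$ the weight $\rho^2W$ is comparable to $\epsilon^{9/4}B_{35/8}$.

\begin{lemma}\label{l:super}
There are $\kappa,c>0$ such that, for small $\epsilon$ and all $a\in[0,5]$, we have $\Delta B_a\leq-c\rho^{-2}B_a$ on $\TT$.
\end{lemma}
\begin{proof}
Regard $B_a$ as a function of $(t,z')$. Then $\Delta B_a$ is the trace of its Hessian over the tangent plane, plus $\langle\vec H,\nabla B_a\rangle$. As in Lemma \ref{l:barrier}, the trace over any real $n$-plane $\Pi\subset\C^n$ is at most $-\frac18(n-\frac{17}8)\rho^{-2}B_a$. Second derivatives involving $t$ are bounded by $CB_a/(t\rho)\leq C\kappa\rho^{-2}B_a$. By Lemma \ref{l:approx}, the tilt of the tangent plane and the mean curvature contribute at most $C\epsilon^{1/8}\rho^{-2}B_a$.
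\end{proof}

We fix such a $\kappa$, and a cut-off $\chi=\zeta(R)$.

\begin{prop}\label{p:solve}
For small $\epsilon$ there is $u$ such that $\Psi_u$ is SL on $\{R<1\}$ and $[u]_3\leq C\rho^2W$ on $\{R\leq3/4\}$.
\end{prop}
\begin{proof}
We construct the operator $\PP$ of Lemma \ref{l:fixed}. Let $f$ vanish outside $\{R\leq2\}$, with $\|f\|\leq1$.

First solve $\Delta u_1=f$ on $\TT\cap\{t<5\}$ with zero boundary values, by exhaustion. The barrier $B_{35/8}$ gives $|u_1|\leq C\rho^2W$. Let $\chi_1=\zeta(4\rho/\kappa t)$ on $\TT$, extended by zero. Schauder estimates give $[\chi_1u_1]_2\leq C\rho^2W$ on $\{R\leq4\}$.

The function $f-\Delta(\chi_1u_1)$ vanishes where $0<\rho\leq\kappa t/4$. Multiply it by a cut-off which equals $1$ on $\{R\leq3\}$ and is supported in $\{R<4\}$. The result is supported on the sheets, where $\rho$ is comparable to $R$. On the $j$-th sheet it defines a function $f_j$ of $p=(t,Y)\in\R^m\setminus\{0\}$, bounded by $C\epsilon^{9/4}|p|^{9/4}$ in the H\"older norm at scale $|p|$.

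Let $\Gamma_m$ be the fundamental solution on $\R^m$, and let $\Gamma_m^{(4)}(p,p')$ be the Taylor polynomial of degree four of $p\mapsto\Gamma_m(p-p')$ at $p=0$. It is harmonic in $p$. Define
\[
v_j(p)=\int\big(\Gamma_m(p-p')-\Gamma_m^{(4)}(p,p')\big)f_j(p')\,dp' .
\]
Then $\Delta_0v_j=f_j$. Since $4<17/4<5$, splitting the integral at $|p'|=2|p|$ gives $|v_j|\leq C\epsilon^{9/4}|p|^{17/4}$. By Schauder estimates,
\[
[v_j]_2\leq C\sigma^{9/4}R^2\leq C(\rho/R)^{1/8}\rho^2W .
\]

Put $\PP f=\chi_1u_1+\sum_j(1-\zeta_*)v_j$, the $j$-th term being supported on the $j$-th sheet. Then $[\PP f]_2\leq C\rho^2W$. On $\{R\leq3\}$ the difference $\Delta\PP f-f$ has two sources. The derivatives of $\zeta_*$ are supported where $\rho/R\leq C\sigma^{1/2}$, and contribute at most $C\sigma^{1/16}W$. The metric on the sheets is Euclidean up to $C\sigma^2$, which contributes at most $C\sigma^2W$. Hence $\|\chi(\Delta\PP f-f)\|\leq C\epsilon^{1/16}$.

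Lemma \ref{l:approx} gives $\|\chi\theta\|\leq C\epsilon^{5/16}$. Lemma \ref{l:fixed} therefore provides $u$ with $[u]_2\leq C\rho^2W$ such that $\Psi_u$ is SL on $\{R<1\}$. The bound on $[u]_3$ follows by elliptic regularity.
\end{proof}

\subsection{Embeddedness}
We now fix $\epsilon$, small enough for all the above, and let $R\to0$. We know that
\begin{equation}\label{eq:crude}
|\Psi_u-\Psi|\leq C\rho W=o(\rho),\qquad|\Psi_u-\Psi|=O(R^{13/4})\ \text{ outside }\TT .
\end{equation}
A double point of $N$ produces two parts of the core which are separated only in the $s$-direction, by a distance of order $t^3$. There the bound \eqref{eq:crude} is of order $t^{2+1/8}$, which is too weak. We improve it for the coordinate $s$, using the fact that coordinates are harmonic on a minimal submanifold.

\begin{lemma}\label{l:height}
Let $s$ and $s_u$ be the imaginary parts of the first components of $\Psi$ and $\Psi_u$. Then $s_u-s=O(R^{25/8})$.
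\end{lemma}
\begin{proof}
By \eqref{eq:crude} it suffices to work on $\TT'=\TT\cap\{t<1/2\}$. Let $\Delta_u$ be the Laplacian of $\Psi_u$. Its metric differs from that of $\Psi$ by at most $CW\leq C\epsilon^{1/8}$, together with one derivative at scale $\rho$. So Lemma \ref{l:super} also holds for $\Delta_u$, with $c/2$ in place of $c$.

Since $\Delta_us_u=0$, we have
\[
\Delta_u(s_u-s)=-\Delta s-(\Delta_u-\Delta)s .
\]
By Lemma \ref{l:approx} the last term is bounded by $CW\sigma/\rho\leq CW/t$. For the first term,
\[
\Delta s=\langle\vec H,i\partial_t\rangle=\langle\nabla\theta,\nabla t\rangle .
\]
In the coordinates of Lemma \ref{l:approx}, the vector $\partial_t$ is orthogonal to the slices $\{t=\mathrm{const}\}$ up to an angle $C\rho/t$. Indeed, on the core $|\delta'\iota|\leq C\rho/t$, and on the sheets the metric is Euclidean up to $C\sigma^2$. Therefore
\[
|\Delta s|\leq C|\partial_t\theta|+C(\rho/t)|\nabla\theta|\leq CW/t .
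\]
Altogether $|\Delta_u(s_u-s)|\leq C\rho^{-2}B_{27/8}$ on $\TT'$.

On the boundary $\{\rho=\kappa t\}$ we have $|s_u-s|\leq C\rho W\leq CB_{27/8}$. On the compact set $\overline{\TT'}\cap\{t=1/2\}$ the same bound holds with a constant depending on $\epsilon$. As $t\to0$, $s_u-s\to0$ while $B_0\to\infty$. For every $\mu>0$ the maximum principle thus gives
\[
|s_u-s|\leq C_\epsilon B_{27/8}+\mu B_0\quad\text{on }\TT'.
\]
Let $\mu\to0$. Since $\rho\geq\epsilon t^2$, we have $B_{27/8}=O(t^{25/8})$.
\end{proof}

\begin{lemma}\label{l:inj}
$\Psi_u$ is injective on $\{R<r_0\}$ for some $r_0>0$.
\end{lemma}
\begin{proof}
Suppose there are sequences $q\neq q'$ with $\Psi_u(q)=\Psi_u(q')\to0$; we omit the index. By \eqref{eq:crude}, $\rho(q')/\rho(q)\to1$ and $|\Psi(q)-\Psi(q')|=o(\rho)$. By Lemma \ref{l:graph}, $q'\notin B_q$. In particular $q$ and $q'$ do not both lie in the part of $M$ which is a graph over one plane $\R\times A_j\R^n$. Passing to a subsequence, we are in one of three cases.

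\textit{Case 1: $|z'|/R^2\to\infty$.} Then $q$ and $q'$ lie on the graphs over two such planes, with indices $j\neq k$. On these graphs $z'$ is within $O(R^2)$ of $A_j\R^n$ and of $A_k\R^n$, respectively. By \eqref{eq:crude} the perturbation changes $z'$ by $o(|z'|)$. This contradicts Definition \ref{d:sep}(1).

\textit{Case 2: $|z'|=O(R^2)$ and $t>0$.} Then $q=(t,x)$ and $q'=(t',x')$ lie in the core, with $t'-t=o(\delta)$. We may assume $x\to x_\infty$ and $x'\to x'_\infty$ in $N$. These limits are distinct since $q'\notin B_q$. Dividing the $z'$-components by $\delta$ gives $\iota(x_\infty)=\iota(x_\infty')$. By Lemma \ref{l:height},
\[
s_u(q)=-4\epsilon^2t^3\beta(x_\infty)+o(t^3),\qquad s_u(q')=-4\epsilon^2t^3\beta(x'_\infty)+o(t^3).
\]
So $\beta(x_\infty)=\beta(x_\infty')$, contradicting Definition \ref{d:sep}(2).

\textit{Case 3: $|z'|=O(R^2)$ and $t<0$.} Then $q$ and $q'$ lie on sheets $j\neq k$. We may assume $Y(q)/\delta\to y$. The formula for $V_j$ and \eqref{eq:crude} show that $\Psi_u(q)$ has components
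\[
z'=\delta\big(A_j(y+ib_j)+o(1)\big),\qquad s_u=-4\epsilon^2t^3\beta_j(y)+o(|t|^3).
\]
The same holds for $q'$ with $k$ in place of $j$. So $\beta_j=\beta_k$ at $\Pi_j\cap\Pi_k$, contradicting Definition \ref{d:sep}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:susp}]
Since $|\Psi_u|/R\to1$, Lemma \ref{l:inj} shows that the image $L$ of $\Psi_u$ is a properly embedded SL submanifold of a small punctured ball. The core has volume $o(r^m)$ in $\{R<r\}$. The sheets are graphs whose slope tends to zero, and $\nn u\to0$. Hence $L$ has finite volume, and its dilations converge to the union of the $l$ planes with multiplicity one. As $l\geq2$, the origin is a singular point.

For $\nu\in[0,1]$, the angle between the position vector of $\Psi_{\nu u}$ and its tangent plane tends to zero as $R\to0$. So the functions $|\Psi_{\nu u}|$ have no critical points near the origin. Thus $L$ meets small spheres transversally, and its link is diffeomorphic to a level set $\{R=r\}$.

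In the core, this level set is a graph $t=t(x)$ over $N$ with its ends truncated. On the $j$-th sheet it is a radial graph over the unit sphere of $\R\times\R^n$ minus a small cap about $(1,0)$, so it is a disc. The disc is attached to the $j$-th end by the identity in the variable $Y/|Y|=y/|y|$. This is precisely the operation of filling in the puncture in the chart $w=y/|y|^2$. The link is therefore diffeomorphic to $\Sigma$.
\end{proof}

\section{Links of isolated special Lagrangian singularities}\label{s:links}

\begin{theorem}\label{thm:main}
Let $m\geq4$ and let $\Sigma$ be a nonempty closed $(m-1)$-manifold. The following are equivalent.
\begin{enumerate}
\item $\Sigma$ is diffeomorphic to the link of an isolated SL singularity in $\C^m$.
\item $\Sigma$ is orientable and $T\Sigma\otimes\C$ is trivial.
\end{enumerate}
The singularity can be chosen to have a unique tangent cone, which is a finite union of planes of multiplicity one.
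\end{theorem}
\begin{proof}
Assume (1). The SL submanifold $L$ is oriented and $TL|_\Sigma\simeq T\Sigma\oplus\R$, so $\Sigma$ is orientable. Since $L$ is Lagrangian, $TL\otimes\C$ is trivial. Thus $T\Sigma\otimes\C$ is stably trivial. A stably trivial complex bundle of rank $n$ over an $n$-manifold is trivial, which proves (2).

Assume (2). If $\Sigma$ is connected, combine Proposition \ref{p:sep} and Theorem \ref{thm:susp}. In general, apply this to each component. Rotate the resulting singularities by generic elements of $\mathrm{SU}(m)$, so that their tangent cones meet only at the origin. They are then disjoint in a small punctured ball, and we take their union.
\end{proof}

\begin{corollary}\label{c:examples}
The following are links of isolated SL singularities.
\begin{enumerate}
\item In $\C^4$, every closed orientable $3$-manifold.
\item In $\C^5$, a closed connected orientable $4$-manifold if and only if its signature is zero.
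\item In $\C^m$, $m\geq4$, every closed stably parallelizable $(m-1)$-manifold, in particular every homotopy sphere.
\item In $\C^m$, $m\geq5$, a manifold with any prescribed finitely presented fundamental group.
\end{enumerate}
\end{corollary}
\begin{proof}
Orientable $3$-manifolds are parallelizable, which gives (1). On a closed connected oriented $4$-manifold, $T\Sigma\otimes\C$ has $c_1=0$, so it is trivial exactly when $c_2=-p_1$ vanishes. The signature theorem gives (2). Statement (3) follows from the remark on stably trivial bundles above, and from the stable parallelizability of homotopy spheres \cite{KM}. For (4), embed a presentation complex in $\R^m$ and take the boundary of a regular neighbourhood.
\end{proof}

\subsection{Comparison to other results in the literature}
The cones of \cite{HL}, \cite{Has}, \cite{Jsym}, \cite{CM}, \cite{HK} and \cite{HOP} have smooth links, a property which our tangent cones lack. On the other hand, the topology of their links is dictated by the method of construction. Dimler and Gaia \cite{DG} produce non-conical SL singularities, and submanifolds with several singular points, whose links are those of given cones. We are not aware of an earlier example of an isolated SL singularity whose link is a hyperbolic $3$-manifold.

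The closest earlier result is due to Ye \cite{Ye}, who constructs isolated SL singularities in $\C^{n+1}$, $n\geq3$, with cylindrical tangent cones. Sz\'ekelyhidi \cite{Sz} had done this for minimal hypersurfaces. The shrinking construction of Section \ref{s:susp}, and the use of weights in the distances to both the origin and the axis, follow that line of work. Three further points are needed to prescribe the link. The model is inserted along a single ray, so that only one copy of it appears. Its planes need not pass through a common point. Finally, it may be immersed, and embeddedness is recovered from its lift by Lemma \ref{l:height}.

Haskins and Pacini \cite{HP} showed that the SL cone over $\mathrm{SU}(3)/\mathrm{SO}(3)$ cannot be smoothed, because its link does not bound. Theorem \ref{thm:main} realizes every obstruction of this kind which is compatible with the Lagrangian condition. Any non-bounding manifold satisfying condition (2) is the link of an isolated SL singularity which is not a limit of smooth oriented submanifolds converging smoothly away from the singular point.

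\subsubsection*{Concluding remarks}
Theorem \ref{thm:main} does not determine the links of \textit{regular SL cones}, and our method does not extend directly to that question. In a conical construction the correction on each plane would be homogeneous of degree two. This is an exceptional weight for the Laplacian, and it imposes balancing conditions at every end of the model. By letting the model shrink faster than the distance to the origin we work instead at the weight $17/4$, where no such conditions arise. We do not know whether every manifold in Theorem \ref{thm:main} is the link of a cone.

The case $m=3$ is also not covered, since Section \ref{s:models} and Lemma \ref{l:super} use $n\geq3$. Finally, the density of our singularity is the number of ends of the model, over which the proof gives no useful control. It would be interesting to bound the least possible density in terms of the topology of the link.

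\end{document}
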